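\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Path Following with Friction:\\ Linear Programming in $\Ot(mn+n^{\omega})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves linear programs with $m$ variables, $n\le m$ equality constraints and two-sided bounds to accuracy $\epsilon$ in expected time $\Ot((mn+n^{\omega})\log(1/\epsilon))$. Up to logarithmic factors, this is the time to read a dense constraint matrix and solve one $n\times n$ linear system. Dense linear programs of every shape can therefore be solved within the best known running time for least squares. The previous bounds were $\Ot(mn+n^{2.5})$, due to van den Brand, Lee, Liu, Saranurak, Sidford, Song and Wang, and $m^{\omega+o(1)}$, due to Jiang, Kyng and Z\"ocklein. The result extends to $\ell_1$ regression and to sums of arbitrary convex Lipschitz functions of linear forms. A variant uses $\Ot(n\cdot\nnz(A)\log(1/\epsilon))$ exact arithmetic operations, which is nearly quadratic for sparse square programs.

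The algorithm halves the duality gap by simulating a Hamiltonian system with a small amount of randomly sampled dry friction. The friction bounds the total distance that the coordinates travel, and it absorbs the errors made by updating them lazily. Neither a matrix inverse nor leverage scores have to be maintained.
\end{abstract}

\section{Introduction}

Linear programming is a basic problem of optimization, and its fastest algorithms are built from solvers for linear systems. A long-standing question is how much more the inequalities should cost than the linear algebra. Least squares with a dense $m\times n$ matrix can be solved to high accuracy in $\Ot(mn+n^\omega)$ time \cite{CW13,NN13,Coh16}.\footnote{We use $\Ot(\cdot)$ to hide factors polylogarithmic in $m$. We let $\omega$ be any constant such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations. In informal comparisons we omit the logarithmic dependence on the accuracy.} Can the same be done for linear programming?

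Lee and Sidford \cite{LS13a,LS13b} took a major step in this direction. They showed that
\begin{equation}\label{eq:lp}
\OPT=\min\{c^Tx\;:\;A^Tx=b,\ l\le x\le u\},\qquad A\in\R^{m\times n},
\end{equation}
reduces to $\Ot(\sqrt n)$ linear systems, however large $m$ is. Much of the later work amortizes the cost of these systems. It has matched the cost of least squares at the two extremes: for $m\ge n^{1.5}$ \cite{BLL21}, and very recently for $m=n^{1+o(1)}$ \cite{JKZ26}. In between there remained a polynomial gap.

In this paper we close that gap.

\begin{thm}\label{thm:main}
Suppose that $A$ has full column rank, that $l<u$ are finite, and that \eqref{eq:lp} is feasible. Let $x_{\rm mid}=(l+u)/2$ and $0<\epsilon\le1/2$. There is a randomized algorithm that runs in expected time $\Ot((mn+n^\omega)\log(1/\epsilon))$ and always returns an $x$ with $l\le x\le u$,
\[
c^Tx\le\OPT+\epsilon\sum_i|c_i|(u_i-l_i),\qquad\text{and}\qquad A^Tx-b=\tau\,(A^Tx_{\rm mid}-b)\ \text{ for some }\tau\in[0,\epsilon].
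\]
If we are also given a feasible $x^0$ with $\min\{x^0_i-l_i,u_i-x^0_i\}\ge(u_i-l_i)/U$ for all $i$, then we can have $A^Tx=b$ exactly, in expected time $\Ot((mn+n^\omega)\log(U/\epsilon))$.
\end{thm}

Programs in standard form are covered, as usual, by taking $u$ to be a bound on the size of an optimal solution. For dense matrices the term $mn$ is the size of the input. A polynomial improvement of the term $n^\omega$ would give the same improvement for solving dense linear systems to high accuracy.

\subsection{Previous Work}

Table~\ref{tab} lists earlier running times. The method of Lee and Sidford was motivated by maximum flow and minimum cost flow, which have since been solved in almost linear time using the structure of graphs \cite{CKL22}. For general matrices there have been two lines of work.

The first treats the program as square. Cohen, Lee and Song \cite{CLS19} reached the matrix multiplication time then known, and \cite{JSWZ21} reduced an additive term. Jiang, Kyng and Z\"ocklein \cite{JKZ26} removed the additive terms altogether. They reduce the duality gap by a constant factor per step. In each step they form one $m\times m$ projection matrix and then recenter by coordinate mirror descent, using an $\ell_1$ stability property of the central path.

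The second line continues \cite{LS13a,LS13b} and aims at tall programs. It combines weighted barriers with inverse maintenance \cite{LS15} and with data structures that find the coordinates that have changed \cite{BLSS20,BLL21}. These methods take $\Ot(\sqrt n)$ steps and apply an $n\times n$ matrix in each, which costs $n^{2.5}$ in total.

\begin{table}[H]
\centering
\begin{tabular}{|c|l|l|}
\hline
Year & Authors & Running time\\
\hline\hline
1984 & Karmarkar \cite{Kar84} & $m^{3.5}$\\
1989 & Vaidya \cite{Vai89} & $m^{1.5}n$\\
2013 & Lee and Sidford \cite{LS13a,LS13b} & $\sqrt n\,(\nnz(A)+n^\omega)$\\
2015 & Lee and Sidford \cite{LS15} & $\sqrt n\,(\nnz(A)+n^2)$\\
2019 & Cohen, Lee and Song \cite{CLS19} & $m^\omega+m^{2.5-\alpha/2}+m^{2+1/6}$\\
2020 & van den Brand, Lee, Sidford and Song \cite{BLSS20} & $mn+n^3$\\
2021 & van den Brand et al.\ \cite{BLL21} & $mn+n^{2.5}$\\
2026 & Jiang, Kyng and Z\"ocklein \cite{JKZ26} & $m^{\omega+o(1)}$\\
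\hline
2026 & This paper & $mn+\min\{n^\omega,\ n\cdot\nnz(A)\}$\\
\hline
\end{tabular}
\caption{Selected operation counts for linear programming, without logarithmic factors. In this table $\alpha$ is the dual exponent of matrix multiplication.}\label{tab}
\end{table}

\subsection{Our Approach}

Like \cite{JKZ26}, we halve the duality gap with one matrix inversion followed by a first order method. We cannot afford their explicit projection, which has $m^2$ entries. We cannot even multiply all the rows of $A$ by an $n\times n$ preconditioner. We therefore precondition only a sketch of $A$ with $\Ot(n)$ rows and use the original rows as they are.

These two sets of rows define a skew-symmetric matrix $K$ with $\|K\|_2\le1$, which we hold in factored form. We follow the flow
\[
\dot\sigma=\gamma+K\nabla\En(\sigma),\qquad\En(\sigma)=\sum_i\Phi_i(\sigma_i).
\]
It describes a particle whose position is a dual point. Each row of $A$ pushes on the particle, and these forces are the primal variables. The sketched rows measure its momentum. Since $K$ is skew-symmetric, only the drift $\gamma$ changes the energy $\En$, so the momentum stays bounded. The forces therefore nearly balance on average, which says that their average is nearly primal feasible. After polylogarithmic time the averaged forces and positions halve the gap.

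The difficulty is to simulate this flow in $\Ot(mn)$ time. Updating one force costs $O(n)$, so we can make only $\Ot(m)$ updates. Let $\xi_i\ge1$ bound the current curvature of $\Phi_i$. The energy keeps $\sum_i\xi_i=\Ot(m)$. It is natural to update the force $f_i$ only after $\sigma_i$ has moved by $\delta/\sqrt{\xi_i}$, for a small $\delta$. With $v=Kf$, both the rate of updates and the energy error are then governed by
\[
V=\sum_i\sqrt{\xi_i}\,|v_i|.
\]
The first is about $V/\delta$ and the second about $\delta V$. The flow may oscillate rapidly, however, and conservation of energy does not keep $V$ near $m$.

We add the friction force $T^{-1}\sqrt{\xi_i}\,\mathrm{sign}(v_i)$, where $T$ is polylogarithmic. It dissipates energy at the rate $V/T$. For $\delta\ll1/T$ this pays for the errors of the lazy updates. Since only $\Ot(m)$ energy is available, it also shows that $\int V=\Ot(m)$. The friction is too expensive to compute, but sampling one of its coordinates per step is enough.

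\subsection{Our Contributions}

The main technical result is Theorem~\ref{thm:flow}, which simulates the damped flow in time nearly linear in the size of the factors of $K$. Section~\ref{sec:step} supplies potentials $\Phi_i$ for which one run both reduces the gap and restores centrality, under two-sided bounds. Besides Theorem~\ref{thm:main}, we obtain an algorithm for sparse programs that uses no fast matrix multiplication (Theorem~\ref{thm:sparse}), and algorithms for regression with general convex losses (Theorem~\ref{thm:glm}).

Several ingredients come from earlier work. Taking long steps with one inversion each is the strategy of \cite{JKZ26}, and our function $\psi$ appears there, rescaled, as a regularizer. The Hamiltonian structure of mirror descent in zero-sum games is known \cite{BP19}, as is the use of sampling in such games \cite{GK95,CJST20}. Dry friction has been used in inertial optimization methods to obtain finite convergence \cite{AA20}. Finding changed coordinates with sketches and dyadic time windows follows \cite{BLSS20,DLY21}. To our knowledge, the use of sampled friction to pay for lazy updates is new.

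We count operations on real numbers and do not analyze bit complexity. The polylogarithmic factors are large and we have not optimized them. The algorithm is sequential, so it does not improve the parallel depth of \cite{LS13b}. We leave open whether $mn$ can be replaced by $\nnz(A)$ in Theorem~\ref{thm:main}.

\subsection{Paper Organization}

Sections~\ref{sec:notation} and~\ref{sec:prelim} fix notation and state the results that we cite. Section~\ref{sec:flow} defines the damped flow and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:step} uses it to halve the gap. Section~\ref{sec:alg} proves Theorem~\ref{thm:main}, and Section~\ref{sec:apps} treats sparse programs and regression.

\section{Notation}\label{sec:notation}

\textbf{Vectors and matrices.} Inequalities and quotients of vectors are coordinatewise. We write $\mathbf 1_i$ for the $i$th standard basis vector, $\|K\|_2$ for the operator norm, and $\nnz(A)$ for the number of nonzero entries. Logarithms are natural.

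\smallskip\noindent
\textbf{Model.} Arithmetic operations, comparisons, square roots, exponentials, and uniform or Gaussian random numbers have unit cost.

\smallskip\noindent
\textbf{The parameter $L$.} For a program with $m$ variables we set $L=\lceil C_0\log(2m)\rceil$, where $C_0$ is a sufficiently large absolute constant. In particular $L\ge10^7$, and $Cm L^{40}\le e^{L}$ for each of the explicit constants $C$ that arise below.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Problem}

After shifting and scaling each variable, \eqref{eq:lp} and its dual become
\begin{equation}\label{eq:box}
\min\{c^Tx:A^Tx=b,\ \|x\|_\infty\le1\}\qquad\text{and}\qquad\max_y\ b^Ty-\|Ay-c\|_1.
\end{equation}
For a dual point $y$ we write $s=Ay-c$. If $A^Tx=b$, the duality gap of $(x,y)$ is
\begin{equation}\label{eq:gap}
c^Tx-b^Ty+\|s\|_1=\sum_i(|s_i|-x_is_i).
\end{equation}

\subsection{Sketches and Frames}

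We use three standard probabilistic facts.
\begin{itemize}
\item \emph{Ville's inequality.} A nonnegative supermartingale that starts at $1$ ever reaches $a$ with probability at most $1/a$.
\item \emph{Johnson--Lindenstrauss} \cite{JL84}. If $S$ has $k$ rows and independent $N(0,1/k)$ entries, then for each fixed $z$ we have $\frac12\|z\|_2\le\|Sz\|_2\le2\|z\|_2$ with probability at least $1-2e^{-\Omega(k)}$.
\item \emph{Sparse subspace embeddings} \cite{NN13,Coh16}. In $\Ot(m)$ time one can sample a matrix $\Pi$ with $O(n\log2n)$ rows and $m$ columns that has $k=O(\log2n)$ nonzero entries per column, each $\pm1/\sqrt k$. For each fixed $B\in\R^{m\times n}$, with probability at least $9/10$ we have $\|\Pi Bz\|_2\ge\frac12\|Bz\|_2$ for all $z$.
\end{itemize}
All the linear algebra that we need is contained in the following object.

\begin{defn}[Frame]
A \emph{frame} for $B\in\R^{m\times n}$ is a matrix $\Pi\in\R^{N\times m}$ with $\Ot(m)$ nonzero entries and a matrix $D\in\R^{N\times n}$, where $N\le m$, such that
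\[
B^T\Pi^TD=I,\qquad\|BD^T\|_2\le2,\qquad\|\Pi^Tz\|_\infty\le L\|z\|_\infty\ \text{ for all }z.
\]
\end{defn}

\begin{lem}\label{lem:frame}
If $B$ has full column rank, then in $\Ot(mn+n^\omega)$ time we can compute a pair that is a frame for $B$ with probability at least $9/10$.
\end{lem}

\begin{proof}
Let $\Pi$ be a sparse subspace embedding, or $\Pi=I$ if the embedding would have more than $m$ rows. Compute $C=\Pi B$ and $D=C(C^TC)^{-1}$. Since $C$ has $\Ot(n)$ rows, this takes the stated time. When the embedding succeeds, $C^TC$ is invertible and $C^TD=I$. Since $CD^T$ is an orthogonal projection, $\|BD^Tz\|_2\le2\|CD^Tz\|_2\le2\|z\|_2$. Finally, each column of $\Pi$ has $\ell_1$ norm at most $\sqrt k\le L$.
\end{proof}

\section{The Damped Flow}\label{sec:flow}

In this section we describe the systems that we simulate, the simulation, and its guarantee. Linear programs do not appear again until Section~\ref{sec:step}.

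\subsection{Admissible Systems}

\begin{defn}[Admissible System]\label{def:system}
A \emph{system} consists of:
\begin{itemize}
\item a matrix $G\in\R^{M\times d}$ and a skew-symmetric $J\in\R^{d\times d}$ with $O(d)$ nonzero entries;
\item a drift $\gamma\in[-1,1]^M$;
\item convex $C^2$ functions $\Phi_i:\R\to\R$ and functions $\xi_i:\R\to[1,\infty)$ for $1\le i\le M$, such that $\Phi_i'$ and $\xi_i$ can be evaluated in $O(1)$ time;
\item an integer $T\ge\max\{16,\log(20M)\}$ and a number $R\in[M,MT]$.
\end{itemize}
Put $K=GJG^T$, $\En(\sigma)=\sum_i\Phi_i(\sigma_i)$ and $Q=MT^{10}$. The system is \emph{admissible} if it has the following properties.
\begin{itemize}
\item \emph{Coupling:} $\|K\|_2\le1$.
\item \emph{Stiffness:} $\Phi_i''\le\xi_i$, and $\log\xi_i$ is $2$-Lipschitz.
\item \emph{Supply:} $\En(0)\le R$, and $T\ip{\nabla\En(\sigma)}{\gamma}\le R$ for all $\sigma$.
\item \emph{Coercivity:} $\sum_i\xi_i(\sigma_i)\le16(\En(\sigma)+R)$ whenever $\|\sigma\|_\infty\le Q$.
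\end{itemize}
\end{defn}

\subsection{The Simulation}

Set
\[
X=224R,\qquad\delta=\frac{M}{12XT},\qquad\bar k=1+\lfloor\log_2Q\rfloor,\qquad\delta'=\frac{\delta}{2\bar k}.
\]
After $r$ steps the simulation is at time $t_r$ and position $\sigma_r$. It also has a lazy copy $\tilde\sigma_r$ of the position, which determines the forces $f_{r,i}=\Phi_i'(\tilde\sigma_{r,i})$ and the stiffnesses $\xi_{r,i}=\xi_i(\tilde\sigma_{r,i})$. To \emph{refresh} coordinate $i$ at $r$ is to set $\tilde\sigma_{r,i}=\sigma_{r,i}$. Coordinates that are not refreshed keep their old lazy values. A \emph{window} is an interval $[a2^k,(a+1)2^k]\subseteq[0,Q]$ with integers $a,k\ge0$.

\begin{center}
\begin{tabular}{|p{0.93\textwidth}|}
\hline
$(w,\bar t\,)=\texttt{dampedFlow}$\\
\hline\hline
1. Set $r=0$, $t_0=0$, $\sigma_0=0$, and refresh all coordinates.\\
2. While $t_r<T$:\\
\quad 2a. Abort if $\sum_i\xi_{r,i}>X$ or $r=Q$.\\
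\quad 2b. Let $v_r=Kf_r$, $\Lambda_r=\max\{X,\max_i\sqrt{\xi_{r,i}}\,|v_{r,i}|\}$ and $h_r=\min\{\delta/\Lambda_r,\,T-t_r\}$.\\
\quad 2c. Pick $i$ with probability $\xi_{r,i}/X$ and let $\zeta_r=\dfrac{X\,\mathrm{sign}(v_{r,i})}{T\sqrt{\xi_{r,i}}}\,\mathbf 1_i$.\\
\qquad\ \ With the remaining probability let $\zeta_r=0$.\\
\quad 2d. Set $\sigma_{r+1}=\sigma_r+h_r(\gamma+v_r+K\zeta_r)$ and $t_{r+1}=t_r+h_r$. Increase $r$ by one.\\
\quad 2e. For each window $[r',r]$, mark every $i$ whose last refresh was at or before $r'$ and that satisfies $\sqrt{\xi_{r-1,i}}\,|\sigma_{r,i}-\sigma_{r',i}|\ge\delta'$. Then refresh the marked coordinates.\\
3. With $\beta_r=h_r(1-t_{r+1}/T)$, output $w=\sum_r\beta_r(f_r+\zeta_r)$ and $\bar t=\sum_r\beta_r$.\\
\hline
\end{tabular}
\end{center}

The vectors $\sigma_r$ and $v_r$ are never written down; Section~\ref{sub:impl} gives the implementation. We split the output as $w=\bar f+\bar\zeta$, where $\bar f=\sum_r\beta_rf_r$ and $\bar\zeta=\sum_r\beta_r\zeta_r$.

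In a run that does not abort, the numbers $h_r/T$ sum to one, and for any sequence $(z_r)$
\begin{equation}\label{eq:swap}
\sum_r\frac{h_r}{T}\sum_{r'<r}h_{r'}z_{r'}=\sum_r\beta_rz_r.
\end{equation}
Also $\bar t=(T^2-\sum_rh_r^2)/(2T)$ and $h_r\le1$. Consequently
\begin{equation}\label{eq:avg}
\sum_r\frac{h_r}{T}\,\sigma_r=\bar t\gamma+Kw\qquad\text{and}\qquad\frac T3\le\bar t\le\frac T2.
\end{equation}

\begin{thm}\label{thm:flow}
The procedure \textup{\texttt{dampedFlow}} has an implementation that always stops within time $Md\cdot T^{O(1)}$. On an admissible system, with probability at least $4/5$ it does not abort and the following hold.
\begin{enumerate}
\item[(i)] For all steps $r$: $\|\sigma_r\|_\infty\le Q$, $\ \|\sigma_r-\tilde\sigma_r\|_\infty\le1$, $\ \En(\sigma_r)\le6R$ and $\sum_i\xi_{r,i}\le X$.
\item[(ii)] $\sum_r\frac{h_r}{T}\En(\sigma_r)\le\En(0)+\ip{\bar f}{\gamma}+4M$.
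\item[(iii)] $|\bar\zeta_i|\le1+\frac2T\sum_r\beta_r\xi_{r,i}$ for all $i$.
\end{enumerate}
\end{thm}

\section{Progressing Along the Flow}\label{sec:analysis}

Here we prove Theorem~\ref{thm:flow}. Throughout, the system is admissible and
\[
V_r=\sum_i\sqrt{\xi_{r,i}}\,|v_{r,i}|.
\]
We write $\E_r$ for expectation over $\zeta_r$ given the earlier steps. Note that $h_r$, $\beta_r$ and $V_r$ are determined before $\zeta_r$ is drawn.

\subsection{A Single Step}

We first bound the errors caused by laziness and by sampling.

\begin{lem}\label{lem:basic}
We always have $\sqrt{\xi_{r,i}}\,|\sigma_{r,i}-\tilde\sigma_{r,i}|\le\delta$. In every executed step, $\|\sigma_{r+1}-\sigma_r\|_\infty\le3\delta$ and
\begin{equation}\label{eq:moments}
\E_r\zeta_{r,i}=\frac{\sqrt{\xi_{r,i}}\,\mathrm{sign}(v_{r,i})}{T},\qquad
\E_r|\zeta_{r,i}|\le\frac{\sqrt{\xi_{r,i}}}{T},\qquad
\E_r\sum_i\xi_{r,i}(K\zeta_r)_i^2\le X^2.
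\end{equation}
\end{lem}

\begin{proof}
The interval from the last refresh of $i$ to $r$ splits into at most $2\bar k$ windows. None of them marked $i$, and the stiffness of $i$ was the same throughout. Each therefore contributes less than $\delta'$, which proves the first claim.

The entries of $K$ are at most $1$ in absolute value and $\|\zeta_r\|_1\le X$. So each coordinate moves by at most $h_r(1+\Lambda_r+X)\le3\delta$.

The first two formulas in \eqref{eq:moments} follow from line 2c. Each row of $K$ has Euclidean norm at most $1$, so
\[
\E_r(K\zeta_r)_j^2\le\sum_i\frac{\xi_{r,i}}{X}\cdot\frac{X^2}{\xi_{r,i}}K_{ji}^2\le X.
\]
The last formula follows because $\sum_j\xi_{r,j}\le X$.
\end{proof}

\subsection{Changing the Energy}

The next lemma is the heart of the paper. It shows that the friction absorbs all the errors, and that a multiple of $V_r$ is left over.

\begin{lem}\label{lem:energy}
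With probability at least $19/20$, for all $r$ reached by the run,
\begin{equation}\label{eq:energy}
\En(\sigma_r)+\frac1{4T}\sum_{r'<r}h_{r'}V_{r'}\ \le\ \En(0)+\sum_{r'<r}h_{r'}\ip{f_{r'}}{\gamma}+4M.
\end{equation}
\end{lem}

\begin{proof}
Fix a step and drop the index $r$, so that $\xi_i$ now denotes the number $\xi_{r,i}$. Let $\Delta=h(\gamma+v+K\zeta)$. By Lemma~\ref{lem:basic}, both $\sigma_i$ and $\sigma_i+\Delta_i$ are within $4\delta$ of $\tilde\sigma_i$. In that range $\Phi_i''\le e^{8\delta}\xi_i\le2\xi_i$. Hence the force error $z=\nabla\En(\sigma)-f$ satisfies $|z_i|\le2\delta\sqrt{\xi_i}$, and
\[
\En(\sigma+\Delta)-\En(\sigma)\le\ip{f+z}{\Delta}+\sum_i\xi_i\Delta_i^2.
\]
Since $K$ is skew-symmetric, $\ip fv=0$ and $\ip f{K\zeta}=-\ip v\zeta$. We also have
\[
h\ip z{\gamma+v}\le2\delta h(X+V),\qquad
3h^2\sum_i\xi_i(\gamma_i^2+v_i^2)\le3h^2(X+\Lambda V)\le3\delta h(X+V).
\]
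Therefore
\begin{equation}\label{eq:onestep}
\En(\sigma+\Delta)-\En(\sigma)-h\ip f\gamma\le5\delta h(X+V)+Y_1+Y_2,
\end{equation}
where
\[
Y_1=-h\ip v\zeta,\qquad Y_2=-h\ip{Kz}{\zeta}+3h^2\sum_i\xi_i(K\zeta)_i^2.
\]

Because $h|v_i|\le\delta$, we have $-\delta X\le Y_1\le0$, and by \eqref{eq:moments}, $\E_rY_1=-hV/T$. For $Y_2$ we use $\|Kz\|_2\le2\delta\sqrt X$ and $h\|\zeta\|_2\le\delta$. These give
\[
|Y_2|\le2\delta^2\sqrt X+3\delta^2X\le\delta X.
\]
By \eqref{eq:moments} and Cauchy--Schwarz,
\[
\E_r|Y_2|\le h\sum_i\sqrt{\xi_i}\,|(Kz)_i|+3h^2X^2\le5\delta hX.
\]
Thus $|Y_1+Y_2|\le2\delta X\le M/4$. Since $e^a\le1+a+|a|/4$ for $|a|\le1/4$,
\[
\E_r\,e^{(Y_1+Y_2)/M}\le\exp\Big(\frac hM\Big(-\frac{3V}{4T}+7\delta X\Big)\Big).
\]

Now combine this with \eqref{eq:onestep}, using $5\delta\le1/(2T)$ and $12\delta X=M/T$. We find that
\[
\exp\bigg(\frac1M\Big(\En(\sigma_r)-\En(0)+\sum_{r'<r}h_{r'}\Big(\frac{V_{r'}}{4T}-\ip{f_{r'}}{\gamma}\Big)\Big)-\frac{t_r}{T}\bigg)
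\]
is a supermartingale that starts at $1$. By Ville's inequality it stays below $e^3$ with probability at least $1-e^{-3}\ge19/20$. As $t_r\le T$, this gives \eqref{eq:energy}.
\end{proof}

\begin{lem}\label{lem:noabort}
If \eqref{eq:energy} holds throughout a run, then the run does not abort, $\sum_rh_rV_r\le XT$, and conclusions (i) and (ii) of Theorem~\ref{thm:flow} hold.
\end{lem}

\begin{proof}
By the supply property, the right side of \eqref{eq:energy} is at most $2R+4M\le6R$. Lemma~\ref{lem:basic} gives $\|\sigma_r\|_\infty\le3\delta r\le Q$, so coercivity applies. It gives
\[
\sum_i\xi_{r,i}\le2\sum_i\xi_i(\sigma_{r,i})\le224R=X.
\]
It also gives $\En(\sigma_r)\ge-R$, and hence $\sum_rh_rV_r\le28RT\le XT$.

A step that does not reach time $T$ has either $h_r=\delta/X$ or $h_rV_r\ge\delta$. The number of steps is therefore at most
\[
1+2XT/\delta\le1+24\cdot224^2\,MT^4<Q.
\]
So neither abort condition occurs, and (i) holds. For (ii), average \eqref{eq:energy} with weights $h_r/T$ and use \eqref{eq:swap}.
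\end{proof}

\begin{lem}\label{lem:friction}
Conclusion (iii) of Theorem~\ref{thm:flow} holds with probability at least $19/20$.
\end{lem}

\begin{proof}
Fix $i$. The variable $a_r=T\beta_r|\zeta_{r,i}|$ lies in $[0,1]$, and $\E_ra_r\le\beta_r\xi_{r,i}$. Since $e^a\le1+2a$ on $[0,1]$, the process $\exp\sum_{r'<r}(a_{r'}-2\beta_{r'}\xi_{r',i})$ is a supermartingale. It reaches $e^T$ with probability at most $e^{-T}\le1/(20M)$. Now take a union bound over $i$.
\end{proof}

\subsection{Finding Large Coordinates}

Lines 2b and 2e need the large entries of a matrix-vector product. For a vector $z$ and $\tau>0$ let
\[
H(z,\tau)=\sum_i\min\{z_i^2/\tau^2,\,1\}.
\]

\begin{lem}\label{lem:ds}
Let $G'\in\R^{M\times d'}$. There is a data structure that stores positive weights $a_1,\dots,a_M$ and supports the following operations, where $z=\diag(a)G'q$ and $\Ot$ hides factors polylogarithmic in $Q$.
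\begin{itemize}
\item Initialization takes $\Ot(Md')$ time, and changing one weight takes $\Ot(d')$ time.
\item $\textup{\texttt{list}}(q,\tau)$ returns $\{i:|z_i|\ge\tau\}$ in time $\Ot(d'(1+H(z,\tau)))$.
\item $\textup{\texttt{max}}(q,\tau)$ returns $\Lambda=\max\{\tau,\|z\|_\infty\}$ in time $\Ot(d'(1+H(z,\Lambda)))$.
\end{itemize}
With probability at least $19/20$, the first $3Q$ queries are all answered correctly within these times. The operations may depend on earlier answers.
\end{lem}

\begin{proof}
Build a balanced binary tree on the $M$ rows. Draw one Gaussian matrix $S$ with $O(\log Q)$ rows. At a node with row set $I$, store $S_I\,\diag(a_I)\,G'_I$, where $S_I$ consists of the columns of $S$ indexed by $I$. Changing a weight is a rank one update at $O(\log M)$ nodes. Multiplying a stored matrix by $q$ estimates $\|z_I\|_2$. Suppose for now that all these estimates are within a factor of two.

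For \texttt{list}, start at the root and expand each node whose estimate is at least $\tau/2$. At a leaf, compute $z_i$ exactly. This finds every $i$ with $|z_i|\ge\tau$. An expanded node has $\|z_I\|_2\ge\tau/4$, so $H(z_I,\tau)\ge1/16$. Each level of the tree thus has at most $16H(z,\tau)$ expanded nodes.

For \texttt{max}, let $\tau_0$ be the larger of $\tau$ and twice the estimate at the root. Call \texttt{list} with the thresholds $\max\{\tau,2^{-k}\tau_0\}$ for $k=0,1,\dots$, until the list is nonempty or the threshold $\tau$ has been used. Since $\Lambda\le\tau_0\le4\sqrt M\Lambda$, there are $O(\log 2M)$ calls, and every threshold used is at least $\Lambda/2$.

Finally, consider the run in which all queries are answered exactly. Its queries are independent of $S$. By Johnson--Lindenstrauss and a union bound, with probability at least $19/20$ the estimates at all nodes are accurate for all of them. In that event the actual run coincides with this one, by induction on the operations.
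\end{proof}

\subsection{Running Time}\label{sub:impl}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We store $G^Tf_r$ and a vector $q_r\in\R^d$ with $\sigma_r=Gq_r+t_r\gamma$. Line 2d becomes
\[
q_{r+1}=q_r+h_rJ(G^Tf_r+G^T\zeta_r).
\]
We also store $(q,t)$ at the start of the current window of each length. Any one entry of $\sigma_r$ or $v_r$ can then be computed in $O(d)$ time.

Apply Lemma~\ref{lem:ds} to $G'=[\,G\ \ \gamma\,]$ with weights $\sqrt{\xi_{r,i}}$. Line 2b is one call to \texttt{max}, and line 2e is one call to \texttt{list} per window. A tree of partial sums of the $\xi_{r,i}$ handles lines 2a and 2c. We accumulate $\bar f_i$ from the prefix sums of $\beta_r$, at each refresh of $i$ and at the end. Apart from the queries, each step and each refresh costs $d\cdot T^{O(1)}$.

We now bound the expected cost of the run with exact answers, charging each query as in Lemma~\ref{lem:ds}. For this purpose, stop the run as soon as $\sum_rh_rV_r>XT$. One step has $h_rV_r\le M\delta$, so the stopped run has $\sum_rh_rV_r\le2XT$.

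\emph{Calls to \textup{\texttt{max}}.} The quantity $H$ for step $r$ is at most $V_r/\Lambda_r$. This equals $h_rV_r/\delta$ except in the last step, where it is at most $M$. The total is at most $2XT/\delta+M$.

\emph{Refreshes and calls to \textup{\texttt{list}}.} For a window $W=[r_1,r_2]$ define
\[
z_{W,i}=\sum_{r_1\le r<r_2}\sqrt{\xi_{r,i}}\,(\sigma_{r+1,i}-\sigma_{r,i}),
\]
omitting steps that are not executed. If $i$ is not refreshed strictly inside $W$, then $|z_{W,i}|$ is exactly the number tested in line 2e. So $W$ causes at most $H(z_W,\delta')$ refreshes. The quantity $H$ for its query is at most $H(z_W,\delta')$ plus the number of refreshes strictly inside $W$. Each refresh lies strictly inside at most $\bar k$ windows. It therefore suffices to bound $\E\sum_WH(z_W,\delta')$.

Write $z_W=z'_W+z''_W$, where $z'_W$ is obtained by replacing each $\zeta_r$ by $\E_r\zeta_r$ in the increments. We have
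\[
\sum_i\sqrt{\xi_{r,i}}\,|(K\E_r\zeta_r)_i|\le\sqrt X\,\|\E_r\zeta_r\|_2\le X.
\]
The terms of $z''_{W,i}$ are martingale differences. Summing over the windows of one length and using \eqref{eq:moments},
\[
\sum_W\|z'_W\|_1\le\sum_rh_r(2X+V_r)\le4XT,\qquad
\E\sum_W\|z''_W\|_2^2\le\E\sum_rh_r^2X^2\le\delta XT.
\]
Since $\min\{(a+a')^2,1\}\le2|a|+4a'^2$ for all real $a$ and $a'$,
\[
\E\sum_WH(z_W,\delta')\le\bar k\Big(\frac{8XT}{\delta'}+\frac{4\delta XT}{\delta'^2}\Big)=M\cdot T^{O(1)}.
\]

The expected cost is thus $Md\cdot T^{O(1)}$. We abort when the time spent exceeds twenty times this bound. By Markov's inequality, the stopped run exceeds this limit with probability at most $1/20$. By Lemma~\ref{lem:noabort}, the stopped run is the whole run whenever \eqref{eq:energy} holds. A union bound with Lemmas~\ref{lem:energy}, \ref{lem:friction} and~\ref{lem:ds} completes the proof.
\end{proof}

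\section{Halving the Gap}\label{sec:step}

We return to the program \eqref{eq:box}. We first define the neighborhood of the central path in which we work, then choose the potentials, and then analyze one step.

\subsection{Measuring Centrality}

\begin{defn}[Centered Pair]
Let $\kappa=1000L$ and $\mu>0$. A pair $(x,y)$ with $A^Tx=b$ is \emph{$\mu$-centered} if there is a vector $\rho\in\R^m$ such that, with $s=Ay-c$,
\begin{equation}\label{eq:centered}
\rho_i\ge|s_i|+\mu\ \text{ and }\ \rho_i(1-|x_i|)\ge\frac\mu\kappa\ \text{ for all }i,\qquad\sum_i(\rho_i-x_is_i)\le2m\mu.
\end{equation}
\end{defn}

Such a pair has $\|x\|_\infty<1$, and by \eqref{eq:gap} its duality gap is at most $2m\mu$. The property can be tested in $O(mn)$ time: take the least $\rho$ that satisfies the first two conditions and check the third.

In the rest of this section $(x,y)$ is $\mu$-centered with vector $\rho$. Dividing $c$, $y$ and $\rho$ by $\mu$, we assume that $\mu=1$. We put
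\[
\alpha_i=s_i/\rho_i\in(-1,1),\qquad g_i=\rho_i-x_is_i>0,
\]
so that $\sum_ig_i\le2m$.

\subsection{Coordinate Potentials}

Fix a row and drop its index. For $\sigma\in\R$ let
\[
\ell(\sigma)=\log(\cosh\sigma+\alpha\sinh\sigma),\qquad\psi(\sigma)=|\sigma|-\log(1+|\sigma|).
\]
Both are convex $C^2$ approximations of $|\sigma|$. They satisfy $|\ell'|<1$, $\ell''=1-\ell'^2$, $\psi'(\sigma)=\sigma/(1+|\sigma|)$ and $\psi''\le1$. Define
\begin{equation}\label{eq:potential}
\Phi(\sigma)=(\rho-1)\ell(\sigma)+\psi(\sigma)-\rho x\sigma,\qquad\xi(\sigma)=1+(\rho-1)\ell''(\sigma).
\end{equation}
The term $\ell$ will reduce the gap, and the term $\psi$ will restore centrality. Clearly $\Phi''\le\xi$. Since $\ell'''=-2\ell'\ell''$, the function $\log\xi$ is $2$-Lipschitz.

The force is $\Phi'(\sigma)=\rho(\hat x(\sigma)-x)$, where $\hat x=((\rho-1)\ell'+\psi')/\rho$ takes values in $(-1,1)$. We have $\rho(1-|\hat x|)\ge(\rho-1)(1-|\ell'|)+1-|\psi'|$, and therefore
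\begin{equation}\label{eq:xhat}
\rho(1-|\hat x(\sigma)|)\ge\frac1{1+|\sigma|},\qquad\xi(\sigma)\le1+2\rho(1-|\hat x(\sigma)|).
\end{equation}

The next lemma shows that the energy controls both the stiffness and the error in $\ell(\sigma)\approx|\sigma|$. Its bounds do not deteriorate as $\rho$ grows.

\begin{lem}\label{lem:row}
Let $\Gamma(\sigma)=(\rho-1)(\ell(\sigma)-x\sigma)+Lg$. For all $\sigma$:
\begin{enumerate}
\item[(a)] $\Gamma(\sigma)\ge0$ and $\xi(\sigma)\le1+16\Gamma(\sigma)$;
\item[(b)] $|\sigma|-\ell(\sigma)\le\log(32(m+\Gamma(\sigma)))$;
\item[(c)] if $|\sigma|-\ell(\sigma)\le L$, then $|\sigma+L\alpha|\le\ell(\sigma)+L$.
\end{enumerate}
\end{lem}

\begin{proof}
The statement is unchanged if $\sigma$, $\alpha$ and $x$ all change sign, so assume $\alpha\ge0$. Put
\[
\pi=\frac{1-\alpha}2,\qquad p=\frac{1-x}2,\qquad z=\pi e^{-2\sigma}.
\]
The first condition in \eqref{eq:centered} gives $1/(2\rho)\le\pi\le1/2$. Since $g=\rho(1-x\alpha)$, we have $2\rho\pi\le g$ and $\rho p\le g\le2m$.

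Now $\ell(\sigma)=\sigma+\log(1-\pi+z)$. Using $1-\pi+z\ge(1-\pi)(1+z)$ and $\log(1-\pi)\ge-2\pi$, we get
\begin{equation}\label{eq:row}
\ell(\sigma)-x\sigma\ge\log(1+z)-p\log z+p\log\pi-2\pi,\qquad
\ell''(\sigma)=\frac{4z(1-\pi)}{(1-\pi+z)^2}\le\frac{8z}{(1+z)^2}.
\end{equation}

\emph{Case $\rho\le8m$.} Here $p\log\pi\ge-p\log(16m)$, and
\[
\log(1+z)-p\log z\ge\log(1+\min\{z,1/z\})\ge\frac z{(1+z)^2}.
\]
Since $L\ge1+\log(16m)$, we obtain $\Gamma\ge(\rho-1)z/(1+z)^2$.

\emph{Case $\rho>8m$.} Here $p<1/4$. Concavity of the logarithm gives $\log(1+z)\ge a\log(z/a)$ for $0<a<1$. We apply this with $a=2p$ to half of the term $\log(1+z)$ in \eqref{eq:row}. As $2p/\pi\le4\rho p\le8m$,
\[
\ell(\sigma)-x\sigma\ge\tfrac12\log(1+z)-p\log(8m)-2\pi.
\]
Hence $\Gamma\ge\frac12(\rho-1)\log(1+z)$.

In both cases $\Gamma\ge\frac12(\rho-1)z/(1+z)^2$. With \eqref{eq:row}, this proves (a).

For all $\sigma$ we have $\ell(\sigma)\ge\sigma-2\pi=\sigma-(1-\alpha)$. This proves (b) for $\sigma\ge0$. For $\sigma<0$,
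\[
|\sigma|-\ell(\sigma)=-\log\big(\pi+\pi(1-\pi)/z\big)\le\log(4\rho\min\{z,1\}).
\]
The last argument is at most $32m$ in the first case. In the second case it is at most $16(\rho-1)\log(1+z)\le32\Gamma$. This proves (b).

Finally, $\sigma+L\alpha\le\ell(\sigma)+1-\alpha+L\alpha\le\ell(\sigma)+L$. Under the hypothesis of (c), also $-(\sigma+L\alpha)\le|\sigma|\le\ell(\sigma)+L$.
\end{proof}

\subsection{The Step}

Let $B=\diag(\rho)^{-1}A$ and let $(\Pi,D)$ be a frame for $B$. Our system has $M=m+N\le2m$ coordinates, and we write its position as $(\sigma,\theta)\in\R^m\times\R^N$. The first $m$ coordinates use the potentials \eqref{eq:potential}. The last $N$ use $\Phi=\xi=\cosh$. Set
\[
G=\begin{pmatrix}B&0\\0&D\end{pmatrix},\qquad
J=\frac12\begin{pmatrix}0&I\\-I&0\end{pmatrix},\qquad\text{so that}\qquad
K=\frac12\begin{pmatrix}0&BD^T\\-DB^T&0\end{pmatrix},
\]
and
\[
T=L^4,\qquad\eta=\frac{T}{300L},\qquad\gamma=(\alpha/\eta,\,0),\qquad R=600mL.
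\]

\begin{lem}\label{lem:admissible}
This system is admissible. Moreover, whenever $\|\sigma\|_\infty\le Q$,
\begin{equation}\label{eq:coercive}
\sum_i\Gamma_i(\sigma_i)+\sum_j\cosh\theta_j\le\En(\sigma,\theta)+3mL.
\end{equation}
\end{lem}

\begin{proof}
The conditions on $T$, $R$ and $\gamma$ hold because $L$ is large. Coupling follows from the definition of a frame, and stiffness was checked above. For supply, $\En(0)=N\le R$ and
\[
T\ip{\nabla\En}{\gamma}=300L\sum_i(\hat x_i(\sigma_i)-x_i)s_i\le300L\sum_ig_i\le R.
\]
Since $Q\le2mL^{40}$, we have $\log(1+Q)\le L$. For $|\sigma_i|\le Q$ it follows that
\[
\Phi_i(\sigma_i)=\Gamma_i(\sigma_i)-Lg_i+\psi(\sigma_i)-x_i\sigma_i\ge\Gamma_i(\sigma_i)-Lg_i-L.
\]
Summing gives \eqref{eq:coercive}. By Lemma~\ref{lem:row}(a), the total stiffness is then at most $m+16(\En+3mL)\le16(\En+R)$.
\end{proof}

\begin{center}
\begin{tabular}{|p{0.93\textwidth}|}
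\hline
$(x',y')=\texttt{halveGap}(x,y,\rho,\Pi,D)$, for $\mu=1$\\
\hline\hline
1. Run \texttt{dampedFlow} on the system above. Write $w=(w^\sigma,w^\theta)\in\R^m\times\R^N$.\\
2. Let $Z=L+\bar t/\eta$.\\
3. Output $\displaystyle x'=x+\frac{w^\sigma-\Pi^TDB^Tw^\sigma}{\eta Z\rho}$ and $\displaystyle y'=y+\frac{D^Tw^\theta}{2Z}$.\\[2ex]
\hline
\end{tabular}
\end{center}

\begin{thm}\label{thm:step}
The procedure \textup{\texttt{halveGap}} takes $\Ot(mn)$ time. Given a $\mu$-centered pair and a frame for $B$, it returns a $\mu/2$-centered pair with probability at least $4/5$.
\end{thm}

\begin{proof}
The running time follows from Theorem~\ref{thm:flow} with $d=2n$. Assume that its conclusions hold. By \eqref{eq:avg} we have $101L\le Z\le151L$. The identity $B^T\Pi^TD=I$ gives $A^T(x'-x)=0$.

By conclusion (i) and \eqref{eq:coercive}, all the numbers $\Gamma_i(\sigma_{r,i})$ and $\cosh\theta_{r,j}$ are at most $7R$. Lemma~\ref{lem:row}(b) and the choice of $L$ then give
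\begin{equation}\label{eq:bounded}
|\sigma_{r,i}|-\ell_i(\sigma_{r,i})\le L-1,\qquad\|\theta_r\|_\infty\le L.
\end{equation}
Let $(\bar\sigma,\bar\theta)=\sum_r(h_r/T)(\sigma_r,\theta_r)$. By \eqref{eq:avg},
\[
\bar\sigma=\frac{\bar t}{\eta}\,\alpha+\tfrac12BD^Tw^\theta,\qquad\bar\theta=-\tfrac12DB^Tw^\sigma.
\]
In particular, $s'=Ay'-c$ satisfies $s_i'=\rho_i(\bar\sigma_i+L\alpha_i)/Z$. We now verify \eqref{eq:centered} with $\mu=1/2$.

\medskip\noindent
\emph{The new vector $\rho'$.} Define
\[
\hat\rho_i(\sigma)=(\rho_i-1)(\ell_i(\sigma)+L)+(|\sigma|+L),\qquad
\rho_i'=\frac12+\frac1Z\sum_r\frac{h_r}T\,\hat\rho_i(\sigma_{r,i}).
\]
By \eqref{eq:bounded} and Lemma~\ref{lem:row}(c),
\[
\hat\rho_i(\sigma_{r,i})\ge\rho_i\max\{|\sigma_{r,i}+L\alpha_i|,\ 1+|\sigma_{r,i}|\}.
\]
Averaging gives $\rho'_i\ge|s_i'|+1/2$, which is the first condition. It also gives
\begin{equation}\label{eq:chi}
\rho_i'\ge\frac{\rho_i\chi_i}Z,\qquad\text{where}\qquad\chi_i=\sum_r\frac{h_r}T(1+|\sigma_{r,i}|).
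\end{equation}

\medskip\noindent
\emph{The new primal point.} Consider the averages
\[
\bar x_i=\sum_r\frac{\beta_r}{\bar t}\,\hat x_i(\tilde\sigma_{r,i}),\qquad
\varphi_i=\sum_r\frac{\beta_r}{\bar t}\,\rho_i\big(1-|\hat x_i(\tilde\sigma_{r,i})|\big),\qquad
\bar\xi_i=\sum_r\frac{\beta_r}{\bar t}\,\xi_{r,i}.
\]
They satisfy $\bar f_i=\bar t\rho_i(\bar x_i-x_i)$ and $\rho_i(1-|\bar x_i|)\ge\varphi_i$. By \eqref{eq:xhat}, $\bar\xi_i\le1+2\varphi_i$.

Let $\lambda=L/Z\in[1/151,1/101]$. Then $1/(\eta Z)=(1-\lambda)/\bar t$, so
\begin{equation}\label{eq:newx}
x_i'=\lambda x_i+(1-\lambda)\Big(\bar x_i+\frac{\nu_i}{\rho_i}\Big),\qquad\text{where}\qquad
\nu_i=\frac{\bar\zeta_i+2(\Pi^T\bar\theta)_i}{\bar t}.
\end{equation}
The term $\nu$ collects the friction and the correction for feasibility. By \eqref{eq:bounded} we have $\|\Pi^T\bar\theta\|_\infty\le L^2$. With conclusion (iii) and $\bar t\ge T/3$, this gives
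\begin{equation}\label{eq:nu}
|\nu_i|\le\frac{2\bar\xi_i+9L^2}{T}\le\frac{\varphi_i}4+\frac{11}{L^2},\qquad
\|\nu\|_1\le\frac{2X+9mL^2}{T}\le\frac m4.
\end{equation}

\medskip\noindent
\emph{The second condition.} Since $\lambda/\kappa\ge11/L^2$, equations \eqref{eq:newx} and \eqref{eq:nu} give
\[
\rho_i(1-|x_i'|)\ge\frac\lambda\kappa+(1-\lambda)(\varphi_i-|\nu_i|)\ge\frac{\varphi_i}2.
\]
We have $1+|\tilde\sigma_{r,i}|\le2(1+|\sigma_{r,i}|)$ and $\beta_r\le h_r$. By \eqref{eq:xhat} and Cauchy--Schwarz,
\[
\varphi_i\chi_i\ge\frac1{2\bar t\,T}\Big(\sum_r\frac{\beta_r}{1+|\sigma_{r,i}|}\Big)\Big(\sum_r\beta_r(1+|\sigma_{r,i}|)\Big)\ge\frac{\bar t}{2T}\ge\frac16.
\]
With \eqref{eq:chi}, this yields
\[
\rho_i'(1-|x_i'|)\ge\frac1{12Z}\ge\frac1{1812L}\ge\frac{1/2}\kappa.
\]

\medskip\noindent
\emph{The third condition.} The definitions give the identity
\[
\hat\rho_i(\sigma)-x_i\rho_i(\sigma+L\alpha_i)=\Phi_i(\sigma)+\log(1+|\sigma|)+Lg_i.
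\]
Sum it over $i$ and average over the run. The logarithms are at most $L$, and the remaining terms $\cosh\theta_j$ of the energy are positive. By conclusion (ii) and $\En(0)+4M\le9m$,
\[
\sum_i(\rho_i'-x_is_i')\le\frac m2+\frac{\ip{\bar f}\gamma+9m+3mL}{Z}\le\frac m2+\frac{\ip{\bar f}\gamma}Z+\frac m{25}.
\]
It remains to replace $x$ by $x'$. The vector $x'-x$ lies in the kernel of $A^T$, and $s'-s$ lies in the range of $A$. Hence, by \eqref{eq:newx} and \eqref{eq:nu},
\[
\ip{x'-x}{s'}=\ip{x'-x}{s}=\frac{\ip{\bar f}\gamma}Z+(1-\lambda)\ip\nu\alpha\ge\frac{\ip{\bar f}\gamma}Z-\frac m4.
\]
Subtracting, the terms $\ip{\bar f}\gamma/Z$ cancel, and $\sum_i(\rho_i'-x_i's_i')\le m=2m\cdot\frac12$.
\end{proof}

\section{The Algorithm}\label{sec:alg}

We first solve programs with $b=0$, for which a centered pair is immediate, and then reduce the general case to this one.

\begin{center}
\begin{tabular}{|p{0.93\textwidth}|}
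\hline
$(x,y)=\texttt{solveHomogeneous}(A,c,\epsilon)$\\
\hline\hline
1. Set $x=0$, $y=0$ and $\mu=\|c\|_\infty$.\\
2. While $2m\mu>\epsilon$:\\
\quad 2a. Compute $\rho$, sample a frame by Lemma~\ref{lem:frame}, and run \texttt{halveGap} at scale $\mu$.\\
\quad 2b. If this returns a $\mu/2$-centered pair, adopt it and halve $\mu$.\\
3. Output $(x,y)$.\\
\hline
\end{tabular}
\end{center}

\begin{lem}\label{lem:hom}
Let $A$ have full column rank. Then \textup{\texttt{solveHomogeneous}} returns $x$ and $y$ with
\[
A^Tx=0,\qquad\|x\|_\infty\le1,\qquad c^Tx+\|Ay-c\|_1\le\epsilon.
\]
Its expected running time is $\Ot((mn+n^\omega)\log(2+\|c\|_\infty/\epsilon))$.
\end{lem}

\begin{proof}
The case $c=0$ is trivial. Otherwise the initial pair is $\mu$-centered with $\rho_i=2\mu$. Line 2b keeps the pair $\mu$-centered, so the output is always correct. Each pass through the loop takes $\Ot(mn+n^\omega)$ time, whether or not it succeeds. By Lemma~\ref{lem:frame} and Theorem~\ref{thm:step}, it succeeds with probability at least $\frac9{10}\cdot\frac45>\frac12$.
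\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pass to the form \eqref{eq:box}, so that $x_{\rm mid}=0$. Scale $c$ so that $\|c\|_1=1$. If $c=0$ we leave it unchanged, and the claim about the objective is trivial.

Let $P=3/\epsilon$. Append the row $b^T$ to $A$ and the entry $P$ to $c$, and apply Lemma~\ref{lem:hom}. Write the primal output as $(x,\tau-1)$ with $\tau\in[0,2]$. The equality constraints say that $A^Tx=(1-\tau)b$. Since $|b^Ty-P|\ge P-b^Ty$, the bound on the gap and weak duality give
\[
c^Tx+P\tau\le b^Ty-\|Ay-c\|_1+\epsilon\le\OPT+\epsilon.
\]
Hence $c^Tx\le\OPT+\epsilon$ and $\tau\le3/P=\epsilon$. This proves the first statement.

If $x^0$ is given, then $\|x^0\|_\infty\le1-1/U$. We use $P=3U/\epsilon$, so that $\lambda=U\tau\le1$, and return
\[
x''=(1-\lambda)(x+\tau x^0)+\lambda x^0.
\]
Then $A^Tx''=b$ and $\|x''\|_\infty\le1+\tau-\lambda/U=1$. Finally,
\[
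c^Tx''\le c^Tx+\tau+2\lambda\le c^Tx+P\tau\le\OPT+\epsilon.\qedhere
\]
\end{proof}

\section{Sparse Programs and Regression}\label{sec:apps}

\subsection{Sparse Linear Programs}

Matrix multiplication is used only to build frames. For sparse matrices we can use the Lanczos process \cite{Lan50} instead, with a random diagonal scaling in the manner of \cite{Wie86}.

\begin{thm}\label{thm:sparse}
If $A$ has no zero rows, then Theorem~\ref{thm:main} holds with $mn+n^\omega$ replaced by $n\cdot\nnz(A)$.
\end{thm}

Up to logarithmic factors, this is the cost of solving one linear system by conjugate gradients in exact arithmetic. Like that bound, it relies on exact arithmetic in an essential way.

\begin{proof}
Let $H=B^TB$. Suppose we have a matrix $W$ with $W^THW=I$. The matrices $A$ and $AW$ have the same range, so we may perform the step with $AW$ and $W^Tb$ in place of $A$ and $b$, and multiply the resulting change in $y$ by $W$. The matrix $BW$ has orthonormal columns, so $(I,BW)$ is a frame for it. Forming $BW$ takes $O(n\cdot\nnz(A))$ operations, and $mn\le n\cdot\nnz(A)$.

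To find $W$, choose a vector $z$ and a diagonal matrix $\Theta$ with independent entries uniform in $\{1,\dots,10n^2\}$. The operator $\Theta H$ is self-adjoint for the inner product defined by $H$. The three-term Lanczos recurrence therefore computes an $H$-orthonormal basis for the span of
\[
z,\ \Theta Hz,\ \dots,\ (\Theta H)^{n-1}z
\]
in $O(n\cdot\nnz(A))$ operations.

The determinant of these $n$ vectors is a polynomial of degree at most $n^2$ in $(\Theta,z)$. To see that it is nonzero, take $\Theta=\diag(t,t^2,\dots,t^n)$ with $t\to0^+$. The eigenvalues of $\Theta H$ are positive. Their $k$th elementary symmetric function is the sum of the $k\times k$ principal minors, which has order $t^{k(k+1)/2}$. So the $k$th largest eigenvalue has order $t^k$. For small $t$ the eigenvalues are distinct, and a cyclic vector $z$ exists. By the Schwartz--Zippel lemma, our random choice spans $\R^n$ with probability at least $9/10$. This replaces Lemma~\ref{lem:frame}, and the rest of the proof is unchanged.
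\end{proof}

\subsection{Regression with Convex Losses}

The following theorem covers, for example, the hinge, logistic, Huber and quantile losses. The reduction uses piecewise linear interpolation, a standard device in separable convex optimization \cite{HS90}.

\begin{thm}\label{thm:glm}
Let $A\in\R^{m\times n}$ have full column rank and let $0<\epsilon\le1/2$.
\begin{enumerate}
\item[(a)] In expected time $\Ot((mn+n^\omega)\log(1/\epsilon))$ we can find $y$ with
\[
\|Ay-c\|_1\le\min_{y'}\|Ay'-c\|_1+\epsilon\|c\|_1.
\]
\item[(b)] Let $F(y)=\sum_iF_i((Ay)_i)$, where each $F_i:\R\to\R$ is convex, is $1$-Lipschitz, and can be evaluated in $O(1)$ time. Suppose we know $R$ such that $\|Ay\|_\infty\le R$ whenever $F(y)\le F(0)$. Then in expected time $\Ot((mn+n^\omega)\log^{O(1)}(1/\epsilon))$ we can find $y$ with $F(y)\le\min F+\epsilon R$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is Lemma~\ref{lem:hom}, since $-c^Tx=x^T(Ay'-c)\le\|Ay'-c\|_1$ for every $y'$.

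For (b), rescale so that $R=1$, and let $y^*$ minimize $F$. Let $z_0$ be the largest power of two that is at most $\epsilon/(8m)$, and let
\[
\mathcal N=\{0,\pm z_0,\pm2z_0,\pm4z_0,\dots,\pm2\}.
\]
Given $y$ with $F(y)\le F(0)$, put $\phi_i(z)=F_i((Ay)_i+z)$. Let $\hat\phi_i$ interpolate $\phi_i$ linearly between the points of $\mathcal N$, with slope $-1$ to the left of $-2$ and slope $1$ to the right of $2$. Then $\hat\phi_i$ is convex and $\hat\phi_i\ge\phi_i$. Up to an additive constant, it is a convex combination of the functions $|z-a|$ with $a\in\mathcal N$. So minimizing
\[
\hat F(\Delta)=\sum_i\hat\phi_i((A\Delta)_i)
\]
is an $\ell_1$ regression problem with $O(m\log(m/\epsilon))$ rows, whose right hand side has $\ell_1$ norm at most $2m$.

For $|z|\le2$ we claim that
\[
\hat\phi_i(z/2)\le\tfrac12(\phi_i(0)+\phi_i(z))+2z_0.
\]
If $|z|\ge2z_0$, then $z/2$ lies between two consecutive points of $\mathcal N$ that are both between $0$ and $z$, and the claim follows from convexity. Otherwise it follows from the Lipschitz bound.

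Taking $z=(A(y^*-y))_i$ gives $\min\hat F\le\frac12(F(y)+F(y^*))+2mz_0$. By part (a) we can minimize $\hat F$ to within $mz_0$. The resulting $\Delta$ satisfies
\[
F(y+\Delta)-F(y^*)\le\tfrac12(F(y)-F(y^*))+3mz_0.
\]
We keep the better of $y$ and $y+\Delta$ and repeat. The error at $y=0$ is at most $m$, and $6mz_0\le3\epsilon/4$. So $O(\log(m/\epsilon))$ rounds suffice.
\end{proof}

\end{document}
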